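\documentclass{article}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}

\title{A Bollob\'as--Eldridge--Catlin theorem for hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $k\ge3$ and every sufficiently large $\Delta$, we prove that a $k$-uniform hypergraph on $n$ vertices with minimum codegree at least $\frac{\Delta}{\Delta+1}n+O(1)$ contains every $n$-vertex $k$-uniform hypergraph of maximum degree at most $\Delta$. In particular it has a perfect $F$-tiling for every $F$ of maximum degree at most $\Delta$ whose order divides $n$. The bound is best possible up to the additive constant whenever $k$ is even and $\Delta+1$ is a power of two. We also prove rainbow and ordered versions; the latter is best possible for every even $k$ and every large $\Delta$.
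\end{abstract}

\section{Introduction}

The optimal minimum codegree condition for a perfect $F$-tiling is known for very few $k$-uniform hypergraphs $F$ which are not $k$-partite. Each known case has needed an argument tailored to $F$, a recent example being the theorem of Bowtell, Kathapurkar, Morrison and Mycroft~\cite{BKMM} on the generalised triangle. For graphs there is a sharp condition which depends only on the maximum degree $\Delta$ of $F$, and which applies even if $F$ is connected and spanning: minimum degree $\frac{\Delta}{\Delta+1}n$ suffices for large $n$. In this paper we show that, for large $\Delta$ and up to an additive constant, the same condition suffices in every uniformity.

We use the following definitions. A \emph{$k$-graph} is a hypergraph whose edges are sets of $k$ vertices. Its \emph{maximum degree} is the largest number of edges containing a single vertex. The \emph{minimum codegree} $\delta(H)$ of a $k$-graph $H$ is the smallest number of edges containing a set of $k-1$ vertices. A \emph{perfect $F$-tiling} of $H$ is a collection of copies of $F$ in $H$ whose vertex sets partition $V(H)$.

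\begin{theorem}[Main result]\label{thm:main}
For every $k\ge3$ there exists $\Delta_0$ such that for every $\Delta\ge\Delta_0$ there exists $C$ for which the following holds. Every $k$-graph $H$ on $n\ge k$ vertices with
\[
\delta(H)\ge \frac{\Delta}{\Delta+1}\,n+C
\]
contains every $k$-graph on $n$ vertices with maximum degree at most $\Delta$.
\end{theorem}

To see that the bound can be tight, we slightly unbalance a construction of Sidorenko (see~\cite{KS}). Let $k$ be even and let $q=\Delta+1=2^m\ge4$. The \emph{expanded clique} $E_q^k$ consists of $q$ disjoint blocks of $k/2$ vertices, with the union of any two blocks forming an edge. Its maximum degree is $\Delta$. Let $qk/2$ divide $n$. Label $n$ vertices by elements of $\mathbb{Z}_2^m$, using each label equally often, and then change one label, so that the sum of all labels is non-zero. Let the edges of $H$ be the $k$-sets whose labels have non-zero sum. Then $\delta(H)\ge\frac{\Delta}{\Delta+1}n-k$. In a copy of $E_q^k$ the $q$ block sums are distinct, so the labels of the copy sum to zero. Hence $H$ has no perfect $E_q^k$-tiling. In particular we obtain the following.

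\begin{corollary}
For even $k\ge4$ and every sufficiently large power of two $q$, the minimum codegree threshold for a perfect $E_q^k$-tiling is $(1-1/q)n+O(1)$.
\end{corollary}

We do not claim that Theorem~\ref{thm:main} is tight for other values of $k$ and $\Delta$, and our proof does not apply to small $\Delta$.

\subsection{Perfect tilings and spanning subgraphs of bounded degree}

Hajnal and Szemer\'edi~\cite{HS} proved that minimum degree $\frac{\Delta}{\Delta+1}n$ forces a perfect $K_{\Delta+1}$-tiling of a graph whose order $n$ is divisible by $\Delta+1$. K\"uhn and Osthus~\cite{KO} found the tiling threshold of every graph up to an additive constant. Bollob\'as and Eldridge~\cite{BE} and Catlin~\cite{Catlin} conjectured that minimum degree $(\Delta n-1)/(\Delta+1)$ forces every spanning graph of maximum degree $\Delta$. For fixed $\Delta$ and large $n$ this was recently proved by Kim and Liu~\cite{KL} and, independently, by Lin and Yang~\cite{LY}. Theorem~\ref{thm:main} is the hypergraph counterpart of their result.

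For $k\ge3$, R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS} determined the codegree threshold for perfect matchings, and Mycroft~\cite{Mycroft} found it asymptotically for a large class of $k$-partite tiles. Non-partite tiles whose thresholds are known at least asymptotically include $K_4^3$~\cite{KM,LM}, $K_4^3-e$~\cite{HLTZ}, certain tight cycles~\cite{HLS} and generalised triangles~\cite{BKMM,LNYZ}. For large cliques the focus has been on the order of magnitude of the distance from the threshold to $1$; see~\cite{DHLP,Ind}. For a general tile of maximum degree $\Delta$, the best earlier bound that we know of is due to Lu and Sz\'ekely~\cite{LS}. Their application of the local lemma, which needs only a vertex degree condition, shows that codegree $(1-\frac{1}{2ek\Delta}+o(1))n$ suffices. Theorem~\ref{thm:main} shows that the coefficient of $n$ need not depend on $k$ at all.

\subsection{Rainbow and ordered versions}

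Our proof allows each edge of $F$ to have its own constraint, which need not be symmetric.

\begin{theorem}\label{thm:general}
For every $k\ge3$ there exists $\Delta_0$ such that for every $\Delta\ge\Delta_0$ there exists $C$ for which the following holds. Let $F$ be a $k$-graph on $n$ vertices with maximum degree at most $\Delta$, and let $V$ be a set of size $n$. For each $e\in E(F)$ let $G_e$ be a set of maps $e\to V$. Suppose that for all $v\in e\in E(F)$, each map $e\setminus\{v\}\to V$ extends to at most $n/(\Delta+1)-C$ members of $G_e$. Then there is a bijection $\phi:V(F)\to V$ with $\phi|_e\notin G_e$ for every $e\in E(F)$.
\end{theorem}

Given $k$-graphs $H_e$ on $V$ with $\delta(H_e)\ge\frac{\Delta}{\Delta+1}n+C$, let $G_e$ consist of the injections $e\to V$ whose image is not an edge of $H_e$. Theorem~\ref{thm:general} gives a bijection with $\phi(e)\in E(H_e)$ for all $e$. This is a rainbow copy of $F$ in which the colour of each edge is prescribed. Taking every $H_e$ equal to $H$ gives Theorem~\ref{thm:main}.

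For even $k$, Theorem~\ref{thm:general} is tight up to the constant for \emph{every} $\Delta\ge\Delta_0$. Indeed, let $F$ be a disjoint union of copies of $E^k_{\Delta+1}$, label $V$ by $\mathbb{Z}_{\Delta+1}$, and let $G_e$ consist of the maps which give the two blocks of $e$ the same sum. The existence of $\phi$ determines the sum of all labels, and we can avoid this value by changing at most one label of a balanced labelling.

\subsection{Proof strategy}

For the rest of the paper let $F$, $V$ and $(G_e)$ be as in Theorem~\ref{thm:general}, and put $\eps:=1/(\Delta+1)$. We may assume that $F$ has an edge, so $n\ge C$. A partial map $\phi$ from $V(F)$ to $V$, not necessarily injective, is \emph{valid} if $\phi|_e\notin G_e$ for each edge $e$ in its domain. If $v\in e$ and $\phi$ is defined on $e\setminus\{v\}$, then $e$ \emph{blocks} those $x\in V$ for which sending $v$ to $x$ would give a member of $G_e$. The \emph{list} $L(v)=L_\phi(v)$ consists of the elements blocked by no edge at $v$. So
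\begin{equation}\label{eq:list}
|L(v)|\ge n-\Delta(\eps n-C)=\eps n+\Delta C,
\end{equation}
and valid maps can always be extended greedily. The difficulty is to obtain a bijection.

A \emph{base} is a triple $(D,\phi_0,V')$ in which $D\subseteq V(F)$, the map $\phi_0$ is valid with domain contained in $D$, and $V'\subseteq V$ has size $n-|D|$. A \emph{$\rho$-extension} of the base is a valid map obtained from $\phi_0$ by mapping all but at most $\rho n$ vertices of $V(F)\setminus D$ injectively into $V'$. We prove the next two lemmas in Sections~\ref{sec:abs} and~\ref{sec:emb} respectively.

\begin{lemma}[Absorbing lemma]\label{lem:abs}
Suppose that $1/C\ll\rho\ll\zeta\ll1/\Delta\ll1/k$. There is a base $(D,\phi_0,V')$ with $|D|\le\zeta n$ such that, if this base has a $\rho$-extension, then there is a valid bijection $V(F)\to V$.
\end{lemma}

\begin{lemma}[Embedding lemma]\label{lem:emb}
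Suppose that $1/C\ll\rho\ll\zeta\ll1/\Delta\ll1/k$. Every base $(D,\phi_0,V')$ with $|D|\le\zeta n$ has a $\rho$-extension.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Choose constants as in the two lemmas, and apply Lemma~\ref{lem:emb} to the base given by Lemma~\ref{lem:abs}.
\end{proof}

To prove Lemma~\ref{lem:emb} we embed the vertices in a random order, preferring targets of high priority. Brouwer's theorem provides priorities for which almost every target is used about once on average. This takes the place of the greedy argument with Farkas' lemma in~\cite{BKMM,KM}, as convex combinations of embeddings are of no use when $F$ is connected.

The main obstacle has no analogue in graphs. A vertex of degree $\Delta$ may have far fewer than $\Delta$ neighbours, and is then too likely to be embedded after all of them. In Section~\ref{sec:save} we show that either the edges at a vertex resemble those of an expanded clique, or a random partial embedding makes its list far larger than~\eqref{eq:list} guarantees. Both lemmas rest on this dichotomy. The idea of gaining from overlaps comes from the naive colouring procedure (see~\cite{MR}). We also use lattice-based absorption~\cite{Han,KM,LM,RRS} and a version of the R\"odl nibble~\cite{Rodl}. We do not use the results of~\cite{KL,LY}, but we claim no priority for those parts of our method which also make sense for graphs.

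\subsection{Notation}

A statement made under $x\ll y$ holds whenever $x$ is small enough in terms of $y$, and we ignore rounding where it does not matter. Two vertices of $F$ are \emph{neighbours} if they lie in a common edge, and distances refer to this relation. We write $N(v)$ for the set of neighbours of $v$, put $N[v]:=N(v)\cup\{v\}$, and write $N^2[v]$ for the set of vertices at distance at most two from $v$. So $|N[v]|\le k\Delta$ and $|N^2[v]|\le(k\Delta)^2$. We put $x_+:=\max(x,0)$ and $\|X\|_q:=(\EE|X|^q)^{1/q}$. We use the standard inequalities of Chernoff, Hoeffding and McDiarmid. Throughout,
\[
\gamma:=\Delta^{-1/(4k)}\qquad\text{and}\qquad b:=1.02.
\]

\section{Rigid vertices and large lists}\label{sec:save}

Fix $v\in V(F)$. The \emph{multiplicity} of $u\in N(v)$ is the number of edges containing both $u$ and $v$. The multiplicities sum to at most $k\Delta$. For each edge $e$ at $v$, fix a vertex $\hat e\in e\setminus\{v\}$ of least multiplicity, and call $e$ \emph{wild} if this multiplicity exceeds $\Delta^{1-1/k}$. At most $k\Delta^{1/k}$ vertices have such a large multiplicity, so there are at most $k^k\Delta^{1-1/k}$ wild edges at $v$.

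\begin{definition}\label{def:rigid}
The vertex $v$ is \emph{rigid} if for some $d\ge0.9\Delta$ there are distinct edges $e_0,\dots,e_d$ at $v$ and sets $P_i\subseteq e_i\setminus\{v\}$ such that each $P_i$ consists of at least two vertices, all of multiplicity one, and $P_0\cup P_i\in E(F)$ for $1\le i\le d$.
\end{definition}

Consider the following experiment, where $\mu$ is a distribution on $V$ with all point masses at most $b/n$. Each $u\in N^2[v]$ is \emph{early} with probability $p$ and has a \emph{proposal} $\xi(u)$ with law $\mu$, all independently. An edge $f\subseteq N^2[v]$ is \emph{bad} if $\xi|_f\in G_f$. A vertex of $N(v)$ is \emph{clean} if it is early and lies in no bad edge whose vertices are all early.

\begin{lemma}\label{lem:save}
Suppose that $1/\Delta\ll p\ll1/k$ and that $v$ is not rigid. There are a set $Q\subseteq N(v)$ with $|Q|\le4k$ and a set $\cE$ of edges at $v$, with $\hat e\notin Q$ for all $e\in\cE$, for which the following holds.

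Fix any map $\alpha:Q\to V$ and any outcome of the experiment on $Q\cup\{v\}$. For $e\in\cE$ put $P(e):=e\setminus(Q\cup\{v\})$, and let $B_e$ be the set blocked by $e$ when $Q$ is mapped by $\alpha$ and $P(e)$ by $\xi$. Let $\cE'$ consist of those $e\in\cE$ for which every vertex of $P(e)$ is clean, and put
\[
\Gamma:=\eps|\cE'|-\frac1n\Big|\bigcup_{e\in\cE'}B_e\Big|\ge0.
\]
Then $\Gamma+\eps(\Delta-\deg v)\ge\gamma$ with probability at least $1-\Delta^{-10k}$.
\end{lemma}

We need two tools. The first follows from Theorem~2 of Boucheron, Bousquet, Lugosi and Massart~\cite{BBLM} and Jensen's inequality.

\begin{theorem}[\cite{BBLM}]\label{thm:bblm}
Let $Z$ be a bounded function of finitely many independent random variables, and let $Z^{(i)}$ be its value after the $i$th variable is replaced by an independent copy. For $q\ge2$,
\[
\|Z-\EE Z\|_q\le4\sqrt q\,\Big\|\sum_i(Z-Z^{(i)})^2\Big\|_{q/2}^{1/2}.
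\]
\end{theorem}

\begin{lemma}\label{lem:mom}
Consider independent $V$-valued random variables, of which at most $4k+1$ are constant and the others have point masses at most $b/n$. Consider at most $k\Delta$ events, each saying that $k$ specified variables form a member of a specified $G_e$, where no two events involve the same set of variables. If $X$ is the number of events which occur, then $\|X\|_q$ is bounded in terms of $k$ and $q$.
\end{lemma}

\begin{proof}
We may take $q$ to be an integer. Expand $\EE X^q$ as a sum over sequences of $q$ events. Given an initial segment of such a sequence, only $O_{k,q}(1)$ events involve nothing but constants and variables of that segment. Every other event has conditional probability at most $b\eps$. So each step multiplies the sum by at most $O_{k,q}(1)+k\Delta b\eps=O_{k,q}(1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:save}]
Introduce $\kappa$ with $1/\Delta\ll\kappa\ll1/k$. In this proof asymptotic notation refers to $\Delta\to\infty$ with $k$, $p$ and $\kappa$ fixed. If $\deg v<(1-\kappa)\Delta$ we may take $Q=\cE=\emptyset$, so assume otherwise.

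\medskip\noindent\emph{Step 1: petals and units.}
The intervals $(\Delta^{1-12k\beta},\Delta^{1-\beta}]$, for $\beta=(12k)^{-i}/(20k^2)$ with $i=0,1,\dots,\lfloor k/\kappa\rfloor$, are disjoint. So we can fix one such $\beta$ for which at most $\kappa\Delta$ edges at $v$ contain a vertex whose multiplicity lies in the interval. Call a neighbour of $v$ \emph{heavy} if its multiplicity is above the interval and \emph{light} if it is below. There are at most $k\Delta^\beta$ heavy vertices, so only $o(\Delta)$ edges consist of $v$ and heavy vertices. Discard these edges and the at most $\kappa\Delta$ edges just mentioned. At least $(1-3\kappa)\Delta$ edges at $v$ remain.

The \emph{petal} of a remaining edge $e$ is its set of light vertices, which contains $\hat e$. Partition the edges with each given petal into pairs and at most one singleton, and call the parts \emph{units}. An ordered pair $(U,U')$ of units, with petals $P$ and $P'$, is \emph{useful} if
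\begin{enumerate}[(i)]
\item $P\cap P'=\emptyset$,
\item no edge which contains $v$ or a heavy vertex contains $P\cup P'$, and
\item $P\cup P'\notin E(F)$ or $|U|+|U'|\ge3$.
\end{enumerate}
At most $k\Delta^{2-12k\beta}$ pairs fail (i). There are $O(\Delta^{1+\beta})$ edges containing $v$ or a heavy vertex. Each contains at most $4^k$ pairs of petals, and each petal belongs to $O(\Delta^{k\beta})$ units. Altogether $o(\Delta^2)$ pairs fail (i) or (ii).

\medskip\noindent\emph{Step 2: there are at least $\kappa^2\Delta^2$ useful pairs.}
Suppose not. As there are at least $\Delta/3$ units, fewer than $\kappa\Delta$ of them have size two. So there are at least $(1-5\kappa)\Delta$ singleton units, and their petals are distinct. Join two of these petals if they are disjoint and their union is an edge of $F$. At most $2\kappa^2\Delta^2$ ordered pairs are not joined. Call one of these petals \emph{typical} if it is joined to all but at most $\kappa\Delta$ of them. There are at least $(1-7\kappa)\Delta$ typical petals. Each lies in a triangle of joined petals, and so has size $k/2$. As $k\ge3$, this size is at least two.

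Suppose that distinct typical petals $P_1$ and $P_2$ share a vertex. Each $P_i$ lies in at least $(1-6\kappa)\Delta$ edges $P_i\cup P'$ with $P'$ joined to $P_i$. If $P_1\cup P'$ contains $P_2$, then $P'$ contains a fixed light vertex of $P_2\setminus P_1$, which happens for $o(\Delta)$ petals $P'$. So the shared vertex has degree at least $2(1-6\kappa)\Delta-o(\Delta)>\Delta$, which is impossible.

Hence the typical petals are disjoint. At most $7\kappa\Delta$ edges at $v$ are not singleton units with a typical petal, and these edges meet at most $7k\kappa\Delta$ typical petals. The other typical petals consist of vertices of multiplicity one, and each is joined to at least $0.9\Delta$ of them. So $v$ is rigid, a contradiction.

\medskip\noindent\emph{Step 3: the expectation.}
A pair of units involves at most $4k$ heavy vertices. So there is a set $Q$ of at most $4k$ heavy vertices which contains all the heavy vertices of $\Omega(\Delta^{2-4k\beta})$ useful pairs. From now on consider only units whose heavy vertices all lie in $Q$, and let $\cE$ be their union. Then $P(e)$ is the petal of $e$ for each $e\in\cE$.

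Put $B_U:=\bigcup_{e\in U}B_e$, and call $U$ clean if its petal consists of clean vertices. Choose $x\in V$ uniformly and independently of the experiment, and let $Z$ count the clean units $U$ with $x\in B_U$. Then
\begin{equation}\label{eq:exp}
\EE\Gamma=\sum_U\EE\Big[\one_{U\text{ clean}}\Big(\eps|U|-\frac{|B_U|}{n}\Big)\Big]+\EE(Z-1)_+,
\end{equation}
and all terms are non-negative. We claim that $\EE\Gamma=\Omega(\Delta^{-(4k+1)\beta})$.

Call $U$ \emph{deficient} if $\EE|B_U|<0.99\eps|U|n$. Condition on the petal $P$ of $U$ being early. An edge which meets $P$ and has a vertex outside $P\cup Q\cup\{v\}$ is early and bad with probability at most $pb\eps$. Each of the $O(1)$ other edges meeting $P$ is bad with probability at most $b\eps$. So $U$ fails to be clean with conditional probability at most $2kp$. It follows that a deficient unit contributes at least $p^k(0.01-2kp)\eps$ to~\eqref{eq:exp}. This proves the claim if there are at least $\Delta^{1-(4k+1)\beta}$ deficient units.

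Otherwise $\Omega(\Delta^{2-4k\beta})$ useful pairs contain no deficient unit. Let $(U,U')$ be such a pair, and condition on its petals $P$ and $P'$ being early. Given $x$, the events $x\in B_U$ and $x\in B_{U'}$ are independent. Write their probabilities as $a(x)\eps|U|$ and $a'(x)\eps|U'|$. Both $a$ and $a'$ take values in $[0,b]$ and have mean at least $0.99$. Since $aa'\ge b(a+a')-b^2$, we obtain
\[
\PP(x\in B_U\cap B_{U'})\ge0.97\,|U||U'|\eps^2.
\]
From this we subtract, for each edge $f$ meeting $P\cup P'$, the probability that $x\in B_U\cap B_{U'}$ and that $f$ is early and bad. There are three kinds of edge $f$.
\begin{itemize}
\item Suppose that $f$ has a vertex outside $P\cup P'\cup Q\cup\{v\}$. Exposing this vertex last bounds the probability by $4b^2\eps^2\cdot pb\eps$. Such edges contribute at most $9kp\eps^2$ in total.
\item Among the $O(1)$ other edges, suppose that $f$ misses a vertex $w\in P\cup P'$, say $w\in P$. Expose all proposals except $\xi(w)$, then $x$, and then $\xi(w)$. In turn, $f$ is bad, $x\in B_{U'}$ and $x\in B_U$ with conditional probabilities $O(\eps)$. Such edges contribute $O(\eps^3)$.
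\item In the remaining case $f=P\cup P'$ by (ii), and by (iii) we may assume that $|U'|=2$. Exposing a proposal in $P'$ last shows that the probability that $x\in B_U$ and $f$ is bad is at most $|U|\eps\cdot b\eps=0.51\,|U||U'|\eps^2$.
\end{itemize}
Removing the conditioning, both units are counted by $Z$ with probability at least $0.4p^{2k}\eps^2$. Hence $\EE[Z(Z-1)]=\Omega(\Delta^{-4k\beta})$. Lemma~\ref{lem:mom} and Markov's inequality give $\PP(Z>\Delta^\beta)=O(\Delta^{-3})$. The claim now follows from
\[
(Z-1)_+\ge\Delta^{-\beta}Z(Z-1)-\Delta^2\one_{Z>\Delta^\beta}.
\]
In particular $\EE\Gamma\ge2\Delta^{-5k\beta}$.

\medskip\noindent\emph{Step 4: concentration.}
Let $m(w)$ count the edges $e\in\cE$ with $w\in P(e)$. So $m(w)\le\Delta^{1-12k\beta}$ and $\sum_wm(w)\le k\Delta$. For $u\in N^2[v]\setminus(Q\cup\{v\})$, let $\Gamma^{(u)}$ be the value of $\Gamma$ after the experiment is resampled at $u$. For an edge $f$ with $u\in f\subseteq N^2[v]$, let $I_{f,u}$ indicate that $f$ is bad before or after this resampling. A vertex $w\ne u$ can change between clean and not clean only if it lies in such an edge with $I_{f,u}=1$. Adding an edge to $\cE'$ increases $\Gamma$ by between $0$ and $\eps$. Therefore
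\[
|\Gamma-\Gamma^{(u)}|\le\omega_u:=\eps\Big(m(u)+\sum_{f\ni u}I_{f,u}\sum_{w\in f}m(w)\Big).
\]
Put $q:=\lceil20/\beta\rceil$. By Lemma~\ref{lem:mom}, applied separately to the events before and after resampling, the sums $\sum_{f\ni u}I_{f,u}$ (for fixed $u$) and $\sum_{f\ni w}\sum_{u}I_{f,u}$ (for fixed $w$) have $q$-norm $O(1)$. So $\|\omega_u\|_q=O(\Delta^{-12k\beta})$ and $\|\sum_u\omega_u\|_q=O(1)$. As there are $O(\Delta^2)$ vertices $u$,
\[
\Big\|\sum_u\omega_u^2\Big\|_{q/2}\le\big\|\max_u\omega_u\big\|_q\,\Big\|\sum_u\omega_u\Big\|_q=O(\Delta^{2/q-12k\beta}).
\]
Theorem~\ref{thm:bblm} and Markov's inequality give $\PP(\Gamma<\Delta^{-5k\beta})=O(\Delta^{1-k\beta q})\le\Delta^{-10k}$. Since $\Delta^{-5k\beta}\ge\gamma$, this completes the proof.
\end{proof}

\section{Absorbing}\label{sec:abs}

In this section we prove Lemma~\ref{lem:abs}. We split $V$ into classes within which vertices can be exchanged, and correct imbalances between the classes by the following local moves.

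A \emph{switch at $v$} is a pair $(\phi,\phi')$ of valid injections $N^2[v]\to V$ which differ at $v$, at no more than one neighbour of $v$, and nowhere else. The vertices at which they differ are \emph{moved}, and we require that $\phi'$ sends these outside the image of $\phi$. The switch is \emph{simple} if only $v$ is moved. The reverse pair $(\phi',\phi)$ is also a switch. Every edge at a moved vertex lies in $N^2[v]$, so a valid map extending $\phi$ remains valid when $\phi$ is replaced by $\phi'$.

\begin{lemma}\label{lem:switch}
Suppose that $1/C\ll\zeta\ll1/\Delta\ll1/k$. Let $v\in V(F)$, and let $A,B\subseteq V$ be disjoint with $|A|\ge2$, $|B|\ge n/3$ and $|A\cup B|\ge(1-\zeta)n$.
\begin{enumerate}[(i)]
\item If $X\subseteq V\setminus(A\cup B)$ and $|X|\le C/2$, then there is a simple switch at $v$ which avoids $X$ and has $\phi(v)\in A$ and $\phi'(v)\in B$.
\item There is a switch at $v$, using only elements of $A\cup B$, in which $\phi$ sends every moved vertex to $A$ and $\phi'(v)\in B$.
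\end{enumerate}
\end{lemma}

\begin{proof}
Whenever we choose an image in this proof, we avoid the boundedly many elements already chosen.

\medskip\noindent\emph{Case 1: $v$ is not rigid.}
We find a simple switch within $A\cup B$ which satisfies both statements. Apply Lemma~\ref{lem:save} with $\mu$ uniform on $A\cup B$. Declare all of $Q\cup\{v\}$ to be early. Choose its proposals greedily to form a valid injection into $A\cup B$ with $\xi(v)\in A$, and let $\alpha:=\xi|_Q$. With positive probability the conclusion of Lemma~\ref{lem:save} holds and all proposals are distinct. The restriction of $\xi$ to $Q\cup\{v\}$ and the clean vertices is valid. Extend it greedily to $N[v]$ within $A\cup B$. Then
\[
|L(v)|\ge(1-\eps\deg v+\Gamma)n\ge\gamma n.
\]

If $L(v)$ contains an unused element of $B$, then we have positions for $v$ in both $A$ and $B$. Otherwise $|L(v)\cap A|\ge\gamma n/2$. At most $n/4$ elements are blocked by four or more edges at $v$, and at most $k^k\Delta^{-1/k}n$ are blocked by a wild edge. Choose an unused $x\in B$ of neither kind. Unembed $\hat e$ for each edge $e$ which blocks $x$, move $v$ to $x$, and embed these at most three vertices again greedily in $A\cup B$. The blocked sets of at most $3\Delta^{1-1/k}$ edges at $v$ have changed. So $L(v)$ contains $x$ and at least $\gamma n/2-3\Delta^{-1/k}n\ge\gamma n/4$ elements of $A$, and again we have positions for $v$ in both sets.

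Finally extend greedily to $N^2[v]$. An edge containing a vertex outside $N[v]$ does not contain $v$, so the extension is valid for both positions.

\medskip\noindent\emph{Case 2: $v$ is rigid.}
Let $e_i$ and $P_i$ be as in Definition~\ref{def:rigid}. For (i), choose $\phi(v)\in A$ and greedily embed $N(v)\setminus\bigcup_iP_i$, avoiding $X$. At most $0.1\Delta$ edges at $v$ are now fully embedded, so we can choose $\phi'(v)\in B\cap L(v)$. Embed the rest of $N^2[v]$ one vertex at a time, using the same image in both maps. Each of these vertices shares at most one edge with $v$, so it must avoid at most $\Delta+1$ blocked sets. This leaves at least $(\Delta+1)C$ choices, and so we can avoid $X$.

For (ii), all images are chosen in $A\cup B$. Take distinct $u,u'\in P_0$ and choose $\phi(v),\phi(u)\in A$; this is valid as $k\ge3$. Greedily extend $\phi$ to $N(v)\setminus(\{u'\}\cup P_1\cup\dots\cup P_d)$. None of $e_0,\dots,e_d$ is fully embedded, so we can choose $x\in B\cap L(v)$. Obtain $\phi'$ from $\phi$ by moving $v$ to $x$ and leaving $u$ unembedded for now.

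We next extend both maps, using the same images. A vertex of $P_i$ with $i\ge1$ must avoid at most $\Delta-1$ blocked sets for $\phi$, because the edge $P_0\cup P_i$ contains the unembedded vertex $u'$. It must avoid at most one further set for $\phi'$, arising from $e_i$. So it has at least $\eps n$ possible images, and we can embed $P_1,\dots,P_d$. Then embed $u'$ and $N^2[v]\setminus N[v]$. For these vertices $\phi'$ imposes no further restriction, since the only edge containing $u'$ and $v$ also contains $u$. Finally choose $\phi'(u)\in L_{\phi'}(u)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:abs}]
Introduce constants with $\rho\ll\eta'\ll\eta\ll\nu\ll\zeta\ll1/t_0\ll1/\Delta$. Greedily choose at least $n/(k\Delta)^6$ vertices of $F$, called \emph{centres}, at pairwise distance at least six. No edge meets $N^2[v]$ for two different centres $v$. We build $\phi_0$ from pieces which use different centres and disjoint subsets of $V$, so it will be a valid injection.

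\medskip\noindent\emph{Step 1: the classes.}
Choose a centre $v$ and a map $\psi:N(v)\to V$ uniformly at random. Put $L^*:=L_\psi(v)$ if $\psi$ is valid, and $L^*:=\emptyset$ otherwise. Counting the greedy extensions of $v\mapsto y$ gives
\begin{equation}\label{eq:cover}
\PP(y\in L^*\mid v)\ge\eps^{k\Delta}\qquad\text{for every }y\in V.
\end{equation}
Define $K_y(z):=\PP(y,z\in L^*)$, and give $\mathbb{R}^V$ the inner product $\langle f,g\rangle:=\frac1n\sum_zf(z)g(z)$. By~\eqref{eq:list} and~\eqref{eq:cover}, we have $1\ge\|K_y\|\ge\langle K_y,\one\rangle\ge c:=\eps^{k\Delta+1}$.

The quadratic form $f\mapsto\EE\langle\one_{L^*},f\rangle^2$ is positive semidefinite with trace at most one. So its eigenvectors with eigenvalue above $c^2/16$ span a space $W$ of dimension at most $16/c^2$. Since $K_y=\EE[\one_{y\in L^*}\one_{L^*}]$, every unit vector $f\perp W$ has $\langle K_y,f\rangle^2\le\EE\langle\one_{L^*},f\rangle^2\le c^2/16$. Thus each $K_y$ is within $c/4$ of the unit ball of $W$. Cover this ball by at most $t_0$ sets of diameter at most $c/2$. This partitions $V$ into at most $t_0$ parts such that any $y,z$ in the same part have $\|K_y-K_z\|\le c$, and hence
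\begin{equation}\label{eq:inner}
\langle K_y,K_z\rangle\ge c^2/2.
\end{equation}
Let $V_1,\dots,V_t$ be the parts of size at least $\zeta n/(4t_0)$, which we call \emph{classes}. Let $V_0$ be the union of the other parts, so $|V_0|\le\zeta n/4$. A set $L\subseteq V$ has \emph{type} $i\ge1$ if $|L\cap V_i|\ge\nu n$. By~\eqref{eq:list}, every list has at least one type.

\medskip\noindent\emph{Step 2: a bounded number of simple switches.}
We find a tree on $\{1,\dots,t\}$ and, for each of its edges $ij$, a set of $4t$ simple switches from $V_i$ to $V_j$ and $4t$ from $V_j$ to $V_i$. Suppose that the tree built so far is not spanning. Divide the unused elements of the classes into two sets, according to whether their class is in the tree, and let $B$ be the larger set and $A$ the smaller. Applying Lemma~\ref{lem:switch}(i) $8t^3$ times gives $8t$ disjoint simple switches between the same two classes. Keep these and reverse half of them. In total this step considers at most $8t_0^4(k\Delta)^3\le C/2$ elements of $V$, so the lemma always applies.

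\medskip\noindent\emph{Step 3: absorbers.}
An \emph{absorber} consists of two centres $v,v'$ and a valid injection $\phi$ on $N[v]\cup N[v']$. It \emph{absorbs} $(L,z)$ if
\[
\phi(v)\in L,\qquad\phi(v')\in L_\phi(v)\qquad\text{and}\qquad z\in L_\phi(v').
\]
Suppose that $L$ has type $i$ and $z\in V_i$. Choose $v,v'$ and maps on $N[v]$ and $N[v']$ uniformly and independently. By~\eqref{eq:inner}, both maps are valid and the three conditions hold with probability at least $\frac1n\sum_{y\in L\cap V_i}\langle K_y,K_z\rangle\ge\nu c^2/2$.

Take $\eta n$ independent samples. Discard the invalid ones. Also discard those containing a centre or an element of $V$ which is repeated among the samples or was used in Step~2; the expected number of these is $O_{k,\Delta}(\eta^2n)$. At most $n(n+1)^{k\Delta}$ sets arise as the list of some vertex under some partial map. So Chernoff's and Markov's inequalities give at most $\eta n$ disjoint absorbers such that, for every such list $L$, every type $i$ of $L$ and every $z\in V_i$, at least $\nu c^2\eta n/8$ of them absorb $(L,z)$.

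\medskip\noindent\emph{Step 4: linearly many switches.}
The \emph{vector} of a switch records in its $i$th coordinate the change in the number of vertices mapped to $V_i$. For the switches we use, it has coordinate sum zero and $\ell_1$-norm at most four, so there are at most $t^4$ possibilities. We find linearly independent vectors $\mathbf d_1,\dots,\mathbf d_{t-1}$, and $\eta'n$ switches with each of the vectors $\pm\mathbf d_j$.

Given $\mathbf d_1,\dots,\mathbf d_j$ with $j<t-1$, choose a non-constant $\mathbf h\in\mathbb{R}^t$ orthogonal to them. By replacing $\mathbf h$ with $-\mathbf h$ if necessary, assume that the classes on which $\mathbf h$ is least have total size at most $n/2$. Let $A$ consist of the unused elements of these classes, and $B$ of the unused elements of the other classes. Lemma~\ref{lem:switch}(ii) gives a switch whose vector $\mathbf d$ has $\mathbf h\cdot\mathbf d>0$. Repeating this $2t^4\eta'n$ times gives $2\eta'n$ disjoint switches with a common vector $\mathbf d_{j+1}$. Keep these and reverse half of them.

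\medskip\noindent\emph{Step 5: the base.}
Include in $\phi_0$ all the absorbers, and the first map of each switch from Steps~2 and~4. Call the new positions of the moved vertices \emph{reserved}. There are at most $5t\eta'n$ of these, and none is in $V_0$. For each reserved element, say in $V_i$, take a new centre $v$, called a \emph{spare}. Embed $N(v)$ validly into unused elements so that $L(v)$ has type $i$, and leave $v$ unembedded. This is possible because, by~\eqref{eq:cover}, a uniformly random map on $N(v)$ is valid and gives type $i$ with probability at least $\eps^{k\Delta}|V_i|/n-\nu\ge\nu$, whereas it repeats an element or meets a used or reserved one with probability $O_{k,\Delta}(\eta)$. Finally, map one new centre to each unused element of $V_0$.

Let $D$ consist of the domain of $\phi_0$ and the spares. Let $V'$ be the set of elements which are neither reserved nor in the image of $\phi_0$. Then $|D|\le\zeta n$, $|V'|=n-|D|$ and $V'\cap V_0=\emptyset$.

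\medskip\noindent\emph{Step 6: absorption.}
Consider a $\rho$-extension $\phi$. For each unembedded $w\notin D$ in turn, Step~3 provides a new absorber whose first centre $v$ has $\phi(v)\in L(w)$. Unembed $v$ and put $w$ in its place. After this, all unembedded vertices are centres whose neighbours are embedded and will never move, so their lists stay fixed. Assign to each of them a type of its list, giving the spares their types from Step~5.

Let $a_i$ be the number of uncovered elements of $V_i$ minus the number of unembedded vertices assigned type $i$. All of $V_0$ is covered, and the spares cancel the reserved elements. So $\mathbf a=(a_1,\dots,a_t)$ has coordinate sum zero and $\|\mathbf a\|_1\le2\rho n$. Performing a switch subtracts its vector from $\mathbf a$. Write $\mathbf a=\sum_jc_j\mathbf d_j$ with real $c_j$, so $|c_j|=O_t(\rho n)$. Using the switches from Step~4, subtract $\sum_j\lfloor c_j\rfloor\mathbf d_j$. What remains is an integer vector with coordinate sum zero and $\ell_1$-norm at most $4t$. We reduce it to zero using the simple switches along the tree from Step~2.

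We can now pair each unembedded vertex $w$ with its own uncovered element $z$, lying in the class given by the type assigned to $w$. Since $\rho,\eta'\ll\eta$, each pair can be given its own untouched absorber for $(L(w),z)$. If this absorber has centres $v,v'$, then move $v'$ to $z$, move $v$ to the old position of $v'$, and put $w$ in the old position of $v$. The result is a valid bijection.
\end{proof}

\section{Almost-spanning embeddings}\label{sec:emb}

In this section we prove Lemma~\ref{lem:emb}. We first construct a random valid map with almost the right expected number of vertices at each element of $V$, and then show that one of its outcomes is almost injective. Fix a base $(D,\phi_0,V')$ with $|D|\le\zeta n$, and call the vertices outside $D$ \emph{free}. Put $\lambda:=\eps/10$, and introduce constants with
\[
1/C\ll1/R\ll\rho\qquad\text{and}\qquad1/\Delta\ll p\ll s_0\ll1/k,
\]
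where $1/p$ is an even integer dividing $R$.

Let $\theta\in\mathbb{R}^V$ be a vector of priorities. For $L\subseteq V$ and $0<a\le|L|$, let $g$ be the point of $\{g\in[0,1]^L:\sum_xg(x)=a\}$ nearest to $\theta|_L$ in Euclidean distance, and define the distribution $\pi_{L,a}:=g/a$. It depends continuously on $\theta$ and has point masses at most $1/a$. If $\theta(x)\ge\theta(y)+1$ and $g(y)>0$, then $g(x)=1$, as otherwise moving mass from $y$ to $x$ would reduce the distance. Call sets $S\subseteq S'\subseteq V$ \emph{separated} if $\theta(x)\ge\theta(y)+1$ for all $x\in S$ and $y\notin S'$. For such sets it follows that
\begin{equation}\label{eq:pi}
\pi_{L,a}(S')\ge\min\big(1,|L\cap S|/a\big).
\end{equation}

We extend $\phi_0$ to a random valid map $\phi$ as follows. Independently, each free vertex $u$ receives a uniform time $\tau_u\in[0,1]$ and a proposal $\xi(u)$ with law $\mu:=\pi_{V,0.99n}$. It is \emph{early} if $\tau_u\in I:=(\frac12,\frac12+p]$, and its \emph{slot} is $\lceil R\tau_u\rceil$. Order the free vertices by slot. Break ties by a fixed colouring with $k\Delta$ colours in which neighbours have different colours, and then in a fixed arbitrary way.
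\begin{itemize}
\item \emph{Phase 1.} Consider the early vertices in order, and embed $u$ at $\xi(u)$ if this lies in its current list.
\item \emph{Phase 2.} Consider all free vertices which are still unembedded in order, and embed $u$ according to $\pi_{L,\lambda n}$, where $L$ is its current list.
\end{itemize}

\begin{lemma}\label{lem:key}
Let $S\subseteq S'$ be separated, with $s:=|S|/n\le1-0.9\eps$. If $N^2[v]\cap D=\emptyset$, then
\[
\PP(\phi(v)\in S')\ge(1+\lambda)s-k\Delta/R.
\]
\end{lemma}

\begin{proof}
The vertex $v$ shares its slot with a neighbour with probability at most $k\Delta/R$. We disregard this event, which accounts for the last term. Put $\tau:=\tau_v$ and $J:=[0,\tau]\cup I$. If $v$ is embedded in Phase~2, let $L$ be its list at that moment. Let $Y$ count the edges at $v$ whose other vertices all have times in $J$. Only these edges can block anything at that moment.

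Let $Y^*\ge Y$ count the edges $e$ at $v$ which are wild or have $\tau_{\hat e}\in J$. Given $\tau$, the contribution of the non-wild edges is a weighted sum of independent indicators, with weights at most $\Delta^{1-1/k}$ and total weight at most $\Delta$. So by Hoeffding's inequality, given any $\tau$, with probability at least $1-\Delta^{-3}$ we have
\begin{equation}\label{eq:Y}
\eps Y^*\le|J|\,\eps\deg v+\Delta^{-1/(3k)}.
\end{equation}

\medskip\noindent\emph{Case 1: $s\le s_0$.}
Put $s':=\max(s,\eps)$ and condition on a value $\tau\le5s'$. Then $v$ is not early, and any early neighbour embedded before $v$ is at its proposal. So edges whose other vertices are all early block at most $\Delta p^2b\eps|S|\le|S|/16$ elements of $S$ in expectation. The expected number of other edges counted by $Y$ is at most $\Delta k\tau(\tau+p)\le s'\Delta/16$, since $k\ge3$.

Thus with probability at least $1/2$, edges of the first kind block at most $|S|/4$ elements of $S$ and there are at most $s'\Delta/4$ edges of the second kind. The latter then also block at most $|S|/4$ elements; note that there are none if $s<\eps$. In this event $|L\cap S|\ge|S|/2$. By~\eqref{eq:pi},
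\[
\PP(\phi(v)\in S')\ge5s'\cdot\tfrac12\cdot\min(1,5s/\eps)\ge2s.
\]

\medskip\noindent\emph{Case 2: $s_0<s\le0.99$.}
If $\tau\notin I$ and $\eps Y\le s-\lambda$, then $\phi(v)\in S'$ by~\eqref{eq:pi}. For $\tau\le s-2p$, this bound on $Y$ follows from~\eqref{eq:Y}. For any $\tau$ we have $\EE[\eps Y\mid\tau]\le(\tau+p)^2$, so by Markov's inequality the bound fails with probability at most $\tau^2/s+4p/s_0$. Hence
\[
\PP(\phi(v)\in S')\ge s+\int_s^{\sqrt s}\Big(1-\frac{\tau^2}{s}\Big)\,d\tau-\frac{8p}{s_0}\ge s+\lambda,
\]
because the integral is bounded below by a positive function of $s_0$.

\medskip\noindent\emph{Case 3: $s>0.99$.}
Put $\sigma:=1-s$, so $0.9\eps\le\sigma<0.01$. By~\eqref{eq:pi} we have $\mu(S')=1$, and $\phi(v)\notin S'$ only if $v$ is embedded in Phase~2 with $|L|<(\sigma+\lambda)n$. Call this event \emph{failure}. If~\eqref{eq:Y} holds and $\tau\le0.9$, then failure is impossible. We show that the probability that~\eqref{eq:Y} holds, $\tau>0.9$ and failure occurs is at most $\sigma-0.3\eps+\Delta^{-3}$. This gives $\PP(\phi(v)\in S')\ge s+\lambda$, as required. Note that $J=[0,\tau]$ when $\tau>0.9$.

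Suppose first that $v$ is rigid. Let $X$ count the sets $P_i$ which contain a vertex with time greater than $\tau$. Then $|L|\ge(X+1)\eps n$, so failure implies $X+1\le10\sigma/(9\eps)$. Given $\tau>0.9$, the variable $X$ stochastically dominates $\mathrm{Bin}(d+1,1.9(1-\tau))$, since $1-\tau^2\ge1.9(1-\tau)$. Also $\int_0^1\PP(\mathrm{Bin}(d+1,y)=j)\,dy=1/(d+2)\le\eps/0.9$ for $0\le j\le d+1$. So the probability in question is at most
\[
\frac{10\sigma}{9\eps}\cdot\frac1{1.9}\cdot\frac{\eps}{0.9}\le0.65\sigma\le\sigma-0.3\eps.
\]

Now suppose that $v$ is not rigid, and take $Q$ and $\cE$ from Lemma~\ref{lem:save}. We need the conclusion of that lemma for the random map $\alpha=\phi|_Q$. Condition on all times and proposals. This determines the set $Q'\subseteq Q$ of vertices left for Phase~2, and $\phi|_{Q'}$ equals any given map with probability at most $(\lambda n)^{-|Q'|}$. For each $Q'\subseteq Q$ and each map on $Q'$, apply Lemma~\ref{lem:save} with $\alpha$ equal to this map on $Q'$ and to $\xi$ on $Q\setminus Q'$. Summing, the conclusion fails for $\alpha=\phi|_Q$ with probability at most $(1+1/\lambda)^{4k}\Delta^{-10k}\le\Delta^{-3}$.

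Assume that the conclusion holds. Clean vertices are embedded at their proposals in Phase~1, so when $v$ is embedded each $e\in\cE'$ blocks either $B_e$ or nothing. Each such edge is counted by $Y^*$, since $\hat e$ is early. So if~\eqref{eq:Y} holds and $\tau>0.9$, then
\[
1-|L|/n\le\eps Y^*-\Gamma\le\tau-0.9\big(\Gamma+\eps(\Delta-\deg v)\big)+\Delta^{-1/(3k)}\le\tau-\gamma/2.
\]
Failure then requires $1-\tau<\sigma+\lambda-\gamma/2$, which has probability $(\sigma+\lambda-\gamma/2)_+\le\sigma-0.3\eps$.
\end{proof}

We turn to the rounding step. An \emph{$M$-local process} is a sequence of at most $Mn$ random variables $X_1,X_2,\dots$, taking values in $V$ or in a set of at most $M$ auxiliary symbols, together with sets $A_i$ satisfying $i\in A_i\subseteq\{1,\dots,i\}$, such that
\begin{itemize}
\item $|A_i|\le M$, each index lies in at most $M$ of these sets, and $A_j\subseteq A_i$ whenever $j\in A_i$;
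\item the law of $X_i$ given the earlier variables depends only on those indexed by $A_i$, and gives mass at most $M/n$ to each element of $V$.
\end{itemize}

\begin{lemma}\label{lem:round}
Suppose that $1/n\ll\eta,1/M<1$. Consider an $M$-local process, let $V'\subseteq V$, and put $\ell(x):=\sum_i\PP(X_i=x)$. There is an outcome of positive probability in which at most $\sum_{x\in V'}(1-\ell(x))_++2\eta n$ elements of $V'$ do not occur.
\end{lemma}

\begin{proof}
Here asymptotic notation refers to $n\to\infty$, and all estimates are uniform. Partition the indices into $r=O(1)$ rounds $I_1,\dots,I_r$, each of size at most $\eta^2n/M$, so that $A_i\setminus\{i\}$ always lies in rounds before that of $i$, and no $A_i$ meets a round twice. To do this, sort the indices by $|A_i|$, colour them greedily so that the members of each $A_i$ have distinct colours, and subdivide. Given the earlier rounds, the variables of a round are independent.

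Put $\ell_j(x):=\sum_{i\in I_j}\PP(X_i=x)\le\eta^2$. Define functions on $V$ by $f_1:=1$ and
\[
a_j:=\frac1{\max(f_j,\eta)},\qquad h_j:=1+(1-f_j)a_j,\qquad f_{j+1}:=f_je^{-\ell_jh_j}.
\]
Where $f_j\ge\eta$ we have $h_j=1/f_j$, and so $f_{j+1}\le f_j-(1-\eta)\ell_j$. Hence $f_{r+1}\le(1-\ell)_++\eta$.

Let $\mathcal B$ consist of $\one_{V'}$, the functions $a_j$ and $e^{-\ell_jh_j}$, and all functions on $V$ of the forms
\[
y\mapsto n\,\PP(X_i=y\mid\mathcal H)\qquad\text{and}\qquad y\mapsto n\,\PP(X_{i'}=x\mid\mathcal H,\ X_i=y).
\]
Here $\mathcal H$ is an outcome of the rounds before that of $i$, the index $i'$ is in a later round than $i$, and $x\in V$. We use the value zero when the conditioning event is null. These functions depend only on the part of $\mathcal H$ indexed by $A_i\cup A_{i'}$. So $|\mathcal B|=n^{O(1)}$, and all members of $\mathcal B$ are bounded by $O(1)$.

We fix the variables one round at a time, always keeping an outcome $\mathcal H$ of positive probability. Let $W$ be the set of elements of $V$ which have not yet occurred. We maintain the following properties before round $j$; both are immediate for $j=1$.
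\begin{enumerate}[(P1)]
\item $\sum_xg(x)(\one_W(x)-f_j(x))=o(n)$ for each product $g$ of at most $r+3-j$ members of $\mathcal B$.
\item $\sum_{i'\in I_{j'}}\PP(X_{i'}=x\mid\mathcal H)=\ell_{j'}(x)+o(1)$ for all $j'\ge j$ and $x\in V$.
\end{enumerate}
Put $w:=1+(\one_W-f_j)a_j\ge0$ on $V$, and $w:=1$ on the auxiliary symbols. For $i\in I_j$, let $p_i$ be the law of $X_i$ given $\mathcal H$. By (P1), $p_iw$ has total mass $1+o(1)$. Choose the variables of round $j$ independently, with laws proportional to $p_iw$.

We check the new properties in expectation. As $w=h_j$ on $W$, (P2) shows that each $x\in W$ remains unused with probability $e^{-\ell_j(x)h_j(x)}+o(1)$. So (P1), applied to $ge^{-\ell_jh_j}$, gives the new (P1) in expectation. Each term in the new (P2) depends on at most one variable $X_i$ of round $j$. Under $p_i$ its expectation would be the corresponding old term. By (P1), applied to a product of three functions, the reweighting changes this by $o(1/n)$. So the new (P2) also holds in expectation.

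Changing one variable of round $j$ alters a sum in (P1) by $O(1)$ and a sum in (P2) by $O(1/n)$. By McDiarmid's inequality and a union bound, we can make all these sums lie within $n^{2/3}$ and $n^{-1/3}$ of their respective expectations. This completes the induction. After the last round, (P1) with $g=\one_{V'}$ gives the result.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:emb}]
For $\theta\in[0,R]^V$, let $\ell_\theta(x)$ be the expected number of free vertices which $\phi$ sends to $x$. This is continuous in $\theta$. Consider the map which replaces each $\theta(x)$ by the point of $[0,R]$ nearest to $\theta(x)+\one_{V'}(x)-\ell_\theta(x)$. By Brouwer's theorem it has a fixed point $\theta$, and we write $\ell:=\ell_\theta$. Then $\ell(x)<\one_{V'}(x)$ only if $\theta(x)=R$, and $\ell(x)>\one_{V'}(x)$ only if $\theta(x)=0$.

Choose $j\in\{0,\dots,R-1\}$ for which the separated sets $S:=\{x:\theta(x)\ge j+1\}$ and $S':=\{x:\theta(x)>j\}$ satisfy $|S'\setminus S|\le n/R$. Then
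\begin{equation}\label{eq:def}
\sum_{x\in V'}(1-\ell(x))_+=|V'\cap S'|-\sum_{x\in S'}\ell(x).
\end{equation}
If $|S|>(1-0.9\eps)n$, then by~\eqref{eq:list} and~\eqref{eq:pi} all $|V'|$ free vertices are sent to $S'$, so~\eqref{eq:def} is zero. Otherwise Lemma~\ref{lem:key} applies to all but at most $(k\Delta)^2\zeta n$ vertices of $F$. Since $\zeta\ll1/\Delta$, it gives $\sum_{x\in S'}\ell(x)\ge|S|-k\Delta n/R$. In both cases~\eqref{eq:def} is at most $(k\Delta+1)n/R\le\rho n/2$.

The construction of $\phi$ is an $M$-local process for some $M=M(k,\Delta,R)$. Indeed, take first the slots of the free vertices, which also determine which vertices are early. Then, in order of phase, slot and colour, take one variable for each phase, slot and free vertex $u$. It records the element assigned to $u$ at that moment, or a blank symbol if there is none. Its law depends only on earlier variables belonging to $u$ and its neighbours, and gives mass at most $1/(\lambda n)$ to each element of $V$. Chains of dependencies have length at most $2Rk\Delta+1$, so we may let $A_i$ consist of the indices from which such a chain leads to $i$.

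By Lemma~\ref{lem:round} with $\eta=\rho/4$, in some outcome the free vertices cover all but at most $\rho n$ elements of $V'$. Keep one free vertex at each covered element of $V'$, and unembed the other free vertices. This gives a $\rho$-extension.
\end{proof}

We conclude with a question: does Theorem~\ref{thm:main} hold for every $\Delta\ge1$? If so, it would be tight up to the constant also for $\Delta=1$, because of perfect matchings~\cite{RRS}, and for $k=\Delta=3$, because of perfect $K_4^3$-tilings~\cite{KM,LM}.

\begin{thebibliography}{99}
\bibitem{BE} B. Bollob\'as and S. E. Eldridge, Packings of graphs and applications to computational complexity, \emph{J. Combin. Theory Ser. B} 25 (1978).
\bibitem{BBLM} S. Boucheron, O. Bousquet, G. Lugosi and P. Massart, Moment inequalities for functions of independent random variables, \emph{Ann. Probab.} 33 (2005).
\bibitem{BKMM} C. Bowtell, A. Kathapurkar, N. Morrison and R. Mycroft, Perfect tilings of 3-graphs with the generalised triangle, arXiv:2505.05606.
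\bibitem{Catlin} P. A. Catlin, \emph{Embedding subgraphs and coloring graphs under extremal degree conditions}, PhD thesis, Ohio State University, 1976.
\bibitem{DHLP} M. Delcourt, C. Henderson, T. Lesgourgues and L. Postle, Hypergraph Hajnal--Szemer\'edi, arXiv:2611.26513.
\bibitem{HS} A. Hajnal and E. Szemer\'edi, Proof of a conjecture of P. Erd\H{o}s, in \emph{Combinatorial Theory and its Applications II}, North-Holland, 1970.
\bibitem{Han} J. Han, Decision problem for perfect matchings in dense $k$-uniform hypergraphs, \emph{Trans. Amer. Math. Soc.} 369 (2017).
\bibitem{HLS} J. Han, A. Lo and N. Sanhueza-Matamala, Covering and tiling hypergraphs with tight cycles, \emph{Combin. Probab. Comput.} 30 (2021).
\bibitem{HLTZ} J. Han, A. Lo, A. Treglown and Y. Zhao, Exact minimum codegree threshold for $K_4^-$-factors, \emph{Combin. Probab. Comput.} 26 (2017).
\bibitem{Ind} \emph{Independent sets in hypergraphs with forbidden intersections and degree bounds}, arXiv:2612.37665.
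\bibitem{KM} P. Keevash and R. Mycroft, A geometric theory for hypergraph matching, \emph{Mem. Amer. Math. Soc.} 233 (2015).
\bibitem{KS} P. Keevash and B. Sudakov, On a hypergraph Tur\'an problem of Frankl, \emph{Combinatorica} 25 (2005).
\bibitem{KL} Kim and Liu, as cited in \emph{Prescribing color class sizes under an Ore-type degree condition}, arXiv:2612.29071.
\bibitem{KO} D. K\"uhn and D. Osthus, The minimum degree threshold for perfect graph packings, \emph{Combinatorica} 29 (2009).
\bibitem{LY} J. Lin and H. Yang, Packing sufficiently large graphs with one bounded maximum degree, arXiv:2612.05794.
\bibitem{LNYZ} W. Liu, X. Nie, D. Yang and L.-P. Zhang, Perfect tilings with the generalised triangle in $k$-graphs, arXiv:2508.12311.
\bibitem{LM} A. Lo and K. Markstr\"om, $F$-factors in hypergraphs via absorption, \emph{Graphs Combin.} 31 (2015).
\bibitem{LS} L. Lu and L. Sz\'ekely, Using Lov\'asz Local Lemma in the space of random injections, \emph{Electron. J. Combin.} 14 (2007).
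\bibitem{MR} M. Molloy and B. Reed, \emph{Graph Colouring and the Probabilistic Method}, Springer, 2002.
\bibitem{Mycroft} R. Mycroft, Packing $k$-partite $k$-uniform hypergraphs, \emph{J. Combin. Theory Ser. A} 138 (2016).
\bibitem{Rodl} V. R\"odl, On a packing and covering problem, \emph{European J. Combin.} 6 (1985).
\bibitem{RRS} V. R\"odl, A. Ruci\'nski and E. Szemer\'edi, Perfect matchings in large uniform hypergraphs with large minimum collective degree, \emph{J. Combin. Theory Ser. A} 116 (2009).
\end{thebibliography}

\end{document}
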